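\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{The sharp decoupling constant for the parabola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $(\ell^2,L^6)$ decoupling constant of the parabola at scale $R$ is comparable to $(\log R)^{1/6}$. The appendix extends the upper bound to $C^2$ curves of positive curvature.
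\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Tile the $R^{-1}$ neighborhood of $\mathbb P^1=\{(\xi,\xi^2):|\xi|\le1\}$ by boxes $\theta$ of dimensions about $R^{-1/2}\times R^{-1}$. For a Schwartz function $f$ with Fourier support in this neighborhood, put $f_\theta=(\widehat f\chi_\theta)^\vee$. The decoupling constant $D_p(R)$ is the best constant in
\[
\|f\|_{L^p(\R^2)}\le D_p(R)\Big(\sum_\theta\|f_\theta\|_{L^p(\R^2)}^2\Big)^{1/2}.
\]

The critical exponent is $p=6$. Quadratic Weyl sums give the lower bound $D_6(R)\gtrsim(\log R)^{1/6}$ of Bourgain \cite{Bo}. Bourgain and Demeter \cite{BD} proved $D_6(R)\le C_\epsilon R^\epsilon$, and Li \cite{Li} lowered this to $\exp(O(\log R/\log\log R))$. Guth, Maldague and Wang \cite{GMW} then used a high/low argument to reach $(\log R)^c$ for a large constant $c$. The best previous bound that we know of is $D_6(R)\lesssim\log R$, due to Du \cite{Du}, who also showed that $D_p(R)$ is bounded for $2\le p<6$. We determine the order of growth.

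\begin{theorem}\label{main}
For all $R\ge2$ we have $D_6(R)\lesssim(\log R)^{1/6}$. Consequently
\[ D_6(R)\sim(\log R)^{1/6}. \]
\end{theorem}

The exponent $1/6$ was recently obtained for discrete restriction to $\{(n,n^2):n\in\Z\}$ by Deng, Fan, Guo, Guo and Luo \cite{DFGGL} and by Li and Yung \cite{LY}, improving on \cite{GLY}. Those proofs are $p$-adic. Their counterpart over $\R$ is Du's level set estimate
\begin{equation}\label{du}
\alpha^6|\{|f|>\alpha\}|\lesssim\Big(\sum_\theta\|f_\theta\|_\infty^2\Big)^2\sum_\theta\|f_\theta\|_2^2 .
\end{equation}
The right side of \eqref{du} also appears in the main estimates of \cite{GMW} and \cite{LY}. By H\"older's inequality it is at least $(\sum_\theta\|f_\theta\|_6^2)^3$. The two quantities are comparable for exponential sums, where each $f_\theta$ has a single amplitude. A general $f_\theta$ has about $\log R$ relevant amplitudes, and summing over them accounts for the factor $(\log R)^{5/6}$ between Du's bound and Bourgain's example. Our task is to sum over amplitudes at no cost.

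There are two new ingredients. Proposition \ref{many} is a lossless estimate for functions with arbitrarily many amplitudes. It holds when the constructive interference takes place among arcs longer than $R^{-1/4}$. Proposition \ref{jump} passes to arcs of any prescribed length in one step, with constant loss. Together they give a recursive inequality, Theorem \ref{rec}, from which Theorem \ref{main} follows at once.

Several tools are borrowed. The high/low analysis of square functions comes from \cite{GMW}. Treating all the high frequencies together and using one stopping time is a feature of \cite{DFGGL,LY,Du}. Grouping frequencies without regard to the lengths of the arcs is in the spirit of Cushman, Demeter and Wu \cite{CDW}. We also use the broad/narrow method of Bourgain and Guth \cite{BG}, and a lossless version of the bilinear reduction of \cite{TVV} close to the ones in \cite{DFGGL,Du}. We include a short proof of \eqref{du}, because we need its intermediate steps. The upper bound therefore relies only on textbook harmonic analysis.

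\section{Intuition for the argument}

This section is informal, and the proofs do not depend on it.

Normalize so that the masses $m_\theta=\|f_\theta\|_6^2$ add up to $1$. Write $f=\sum_\rho f^\rho$, where $\rho$ is dyadic and $f^\rho$ collects the wave packets with $|f_\theta|^2\sim\rho m_\theta$. We call $\rho$ the height. The energies $\cE_\rho=\rho^2\|f^\rho\|_2^2$ add up to $O(1)$, and \eqref{du} says that $|\{|f^\rho|>1\}|\lesssim\cE_\rho$. We would like to know that different heights are large in different places.

\medskip
\noindent\textbf{Special case: interference among long arcs.}
Group the $\theta$ into $K\sim1/\rho$ arcs $\tau$ of mass $\rho$. The function $f^\rho$ reaches the level $1$ most efficiently when the $f^\rho_\tau$ have size $1/K$ and are in phase. The model is
\[
\frac1K\sum_{j\le K}e^{2\pi i(jx_1/K+j^2x_2/K^2)},
\]
which has size $\sim1$ on a set of density $K^{-3}=\rho^3$. If the arcs are longer than $R^{-1/4}$, this density can already be seen in a square of side $R^{1/2}$.

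We prove that the model is typical. Suppose that the arcs are longer than $R^{-1/4}$, and that a set $E$ has density $\sigma$ in each $R^{1/2}$-square that it meets. Then the estimate for $f^\rho$ on $E$ improves by a power of $\min(\sigma/\rho^3,\rho^3/\sigma)$. So the local density of the level set of $f$ singles out one height, and the other heights contribute a geometric series.

\medskip
\noindent\textbf{The general case.}
Put $\delta=R^{-1/2}$ and $\ell_k=\delta^{1-2^{-k}}$. After parabolic rescaling, the special case applies inside an arc of length $\ell_k$, to interference among subarcs longer than $\ell_{k+1}$. A high/low argument takes us from the whole parabola directly to the arcs of length $\ell_k$, so the constants do not compound as $k$ grows. We do this for $k<N$. A given wave packet takes part for $O(\log R)$ dyadic levels of $|f|$, and this is the only source of a logarithm. The remaining interference happens inside arcs of length $\ell_N$, which leads to
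\[
D_6(R)^6\lesssim N^{14}\log R+N^6D_6(R^{2^{-N}})^6 .
\]
Since $N^62^{-N}\to0$, a large constant $N$ closes the induction.

\subsection{Technical points}
Arcs of equal mass can have very different lengths. For this reason our high lemma works with arbitrary sectors, and our notion of transversality involves only the shorter of two arcs. Conversely, arcs of equal length can have very different masses, and we sum over these with a stopping time. Finally, estimates are passed from one scale to another through the function $\min(t^5,t^8)$. It leaves room on both sides of the exponent $6$, and it reproduces the $L^6$ norm when we sum over levels.

\section{Proof of Theorem \ref{main} -- the case of one height}

\subsection{Notation and geometry}
Implicit constants are absolute unless indicated otherwise. The spectrum of a function is the support of its Fourier transform. From now on $\theta$ is a real number, which labels the cap
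\[
P_\theta(\delta)=\{\xi\in\R^2:|\xi_1-\theta|\le\delta,\ |\xi_2-2\theta\xi_1+\theta^2|\le\delta^2\}.
\]

\begin{definition}
A \emph{$\delta$-sum} over a finite $20\delta$-separated set $\Theta\subset\R$ is a function $f=\sum_{\theta\in\Theta}f_\theta$, where $f_\theta\in L^2(\R^2)$ has spectrum in $P_\theta(\delta)$. A \emph{block} is a nonempty intersection of $\Theta$ with an interval. For a block $\tau$ and a family $\cT$ of disjoint blocks, write
\[
f_\tau=\sum_{\theta\in\tau}f_\theta,\qquad g_\cT=\sum_{\tau\in\cT}|f_\tau|^2,\qquad g=\sum_{\theta\in\Theta}|f_\theta|^2 .
\]
\end{definition}

The $f_\theta$ are orthogonal, are continuous and vanish at infinity. We use four facts about the parabola.
\begin{enumerate}
\item[(G1)] For $a\in\R$ and $s\ne0$, the map
\[ \xi\mapsto\big(s^{-1}(\xi_1-a),\,s^{-2}(\xi_2-2a\xi_1+a^2)\big) \]
sends $P_\theta(\delta)$ to $P_{(\theta-a)/s}(\delta/|s|)$. In physical space this rescaling is a modulation and a linear change of variables, so it multiplies all our integrals by the same factor.
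\item[(G2)] On $P_\theta(\delta)$ we have $|\xi_2-\xi_1^2|\le2\delta^2$. If $\theta'\ge\theta+20\delta$, a line joining $P_\theta(\delta)$ to $P_{\theta'}(\delta)$ has slope within $3\delta$ of $\theta+\theta'$. This slope is therefore strictly between the tangent slopes $2\theta$ and $2\theta'$.
\item[(G3)] Let $\Gamma_1$ and $\Gamma_2$ be the parts of the parabola over $[-4,\frac1{20}]$ and $[\frac{19}{20},\infty)$. Chords of $\Gamma_1$ have slope in $[-8,\frac1{10}]$, and chords of $\Gamma_2$ have slope at least $\frac25$.
\item[(G4)] If $0\le a\le\theta\le\min(1,a+\ell)$ and $\delta\le\ell^2\le1$, then $P_\theta(\delta)+B(0,\ell^2)\subset P_a(3\ell)$.
\end{enumerate}

For a square $Q$ of side $t$ and a function $u\ge0$, let
\[
\av{u}_Q=\frac1{|Q|}\int u(x)\big(1+\dist(x,Q)/t\big)^{-10}dx .
\]
Let $M$ be the Hardy--Littlewood maximal operator. Then $\av u_Q\lesssim\inf_QMu$, so for disjoint squares and $q>1$,
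\begin{equation}\label{avg}
\sum_Q|Q|\av u_Q^q\lesssim_q\|u\|_q^q .
\end{equation}
Let $\phi_Q$ be a translate and dilate of a fixed Schwartz function $\phi$, with $|\phi_Q|\ge1$ on $Q$ and spectrum in $B(0,1/t)$. Bernstein's inequality for $\phi_Qu$ shows that, if $u$ has spectrum in a ball of radius $O(1/t)$, then
\begin{equation}\label{lc}
\sup_Q|u|^2\lesssim\av{|u|^2}_Q .
\end{equation}
Finally, put
\[
\Psi(t)=\min(t^{5/2},t^4),\qquad\Phi(t)=\Psi(t^2)=\min(t^5,t^8).
\]
Both functions are increasing and doubling. In particular
\begin{equation}\label{split}
\Psi(s+t)\lesssim s^{5/2}+t^4,\qquad\Phi(s+t)\lesssim\Phi(s)+t^5 .
\end{equation}

\subsection{The high lemma}

\begin{lemma}[High lemma]\label{high}
Let $f$ be a $\delta$-sum and let $\cT$ be a partition of $\Theta$ into at most $K$ blocks. For $2<q<\infty$,
\begin{equation}\label{highq}
\|g_\cT-g\|_q^q\lesssim_qK^{q-2}\sum_{\tau\in\cT}\|f_\tau\|_{2q}^{2q}.
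\end{equation}
Moreover,
\begin{equation}\label{highpsi}
\int\Psi\big(K^{-1}|g_\cT-g|\big)\lesssim K^{-2}\sum_{\tau\in\cT}\int\Phi(|f_\tau|).
\end{equation}
\end{lemma}

\begin{proof}
Let $a_\tau=2\min\tau$ and $b_\tau=2\max\tau$. The double sectors $S_\tau=\{a_\tau<\xi_2/\xi_1<b_\tau\}$ are disjoint. Let $T_\tau$ be the operator with multiplier
\[
\operatorname{sgn}(\xi_1)1_{S_\tau}(\xi)=\tfrac12\big(\operatorname{sgn}(\xi_2-a_\tau\xi_1)-\operatorname{sgn}(\xi_2-b_\tau\xi_1)\big).
\]
It is a combination of two directional Hilbert transforms, so it has weak type $(1,1)$ with an absolute constant. Regard $(T_\tau v)_\tau$ as a function on $\cT\times\R^2$. The map $v\mapsto(T_\tau v)_\tau$ has weak $(1,1)$ norm $O(K)$ and $L^2$ norm at most $1$. By the Marcinkiewicz theorem, its $L^{q'}$ norm is $O_q(K^{1-2/q})$.

Fix $\chi\in C_c^\infty(-3,3)$ with $\chi=1$ on $[-2,2]$. The operator $S$ with multiplier $\operatorname{sgn}(\xi_1)(1-\chi(\xi_1/\delta))$ is bounded on $L^q$ uniformly in $\delta$. By duality, arbitrary functions $u_\tau$ satisfy
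\begin{equation}\label{sector}
\Big\|S\sum_\tau T_\tau u_\tau\Big\|_q^q\lesssim_qK^{q-2}\sum_\tau\|u_\tau\|_q^q .
\end{equation}

Take $u_\tau=|f_\tau|^2$. The diagonal terms $|f_\theta|^2$ have spectrum in $\{|\xi_1|\le2\delta\}$. By (G2), the other terms $f_\theta\overline{f_{\theta'}}$ have spectrum in $S_\tau\cap\{|\xi_1|\ge18\delta\}$. Hence $S\sum_\tau T_\tau u_\tau=g_\cT-g$, which proves \eqref{highq}. For \eqref{highpsi}, apply \eqref{sector} to $u_\tau1_{\{u_\tau>1\}}$ with $q=5/2$ and to $u_\tau1_{\{u_\tau\le1\}}$ with $q=4$, and use \eqref{split}.
\end{proof}

\subsection{The broad estimate}
We start with a local form of the classical bilinear estimate, whose proof goes back to \cite{Fe}.

\begin{lemma}[Local bilinear restriction]\label{bil}
Let $f$ be a $\delta$-sum with $\delta\le\frac1{20}$, and let $Q$ be a square of side $t\le\delta^{-2}$. Let $\cT_1$ and $\cT_2$ be families of disjoint blocks in $[-3,0]$ and $[1,\infty)$ respectively. Assume that the $1/t$ neighborhoods of the spectra of the $f_\tau$ have bounded overlap. Then $F_i=\sum_{\tau\in\cT_i}f_\tau$ satisfy
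\[
\int_Q|F_1F_2|^2\lesssim|Q|\,\av{g_{\cT_1}}_Q\av{g_{\cT_2}}_Q .
\]
\end{lemma}

\begin{proof}
The spectrum of $\phi_QF_i$ lies in the $3/t$ neighborhood $N_i$ of $\Gamma_i$. The difference of two points of $N_1\cap(\xi-N_2)$ is within $6/t$ of a chord vector of $\Gamma_1$, and also of a chord vector of $\Gamma_2$. By (G3) it has length $O(1/t)$. So $|N_1\cap(\xi-N_2)|\lesssim|Q|^{-1}$ for all $\xi$. Plancherel and Cauchy--Schwarz give
\[
\|\phi_Q^2F_1F_2\|_2^2\lesssim|Q|^{-1}\|\phi_QF_1\|_2^2\|\phi_QF_2\|_2^2 .
\]
By bounded overlap, $\|\phi_QF_i\|_2^2\lesssim|Q|\av{g_{\cT_i}}_Q$.
\end{proof}

Call two disjoint blocks $I,I'$ \emph{transverse} if
\[ \dist(I,I')\ge\min(\diam I,\diam I'). \]

\begin{lemma}[Broad/narrow lemma]\label{bn}
Suppose that $\Theta$ is partitioned into at most $3A$ blocks $I$ and that $|f(x)|>\lambda$. Then either $|f_I(x)|>\lambda/6$ for some $I$, or $|f_I(x)|,|f_{I'}(x)|>\lambda/(6A)$ for some transverse pair $I,I'$.
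\end{lemma}

\begin{proof}
If the first alternative fails, there are four blocks $I_1<I_2<I_3<I_4$ with $|f_{I_j}(x)|>\lambda/(6A)$. If $\diam I_2\le\diam I_3$, then $I_2,I_4$ are transverse. Otherwise $I_1,I_3$ are transverse.
\end{proof}

\begin{prop}[Broad estimate]\label{broad}
There is an absolute constant $c_0>0$ with the following property. Let $f$ be a $\delta$-sum over the union of two transverse blocks $I_1,I_2$. Let $\cT$ be a partition into at most $K$ blocks, each contained in $I_1$ or in $I_2$. Then for every $\alpha>0$ and every function $b\ge0$, the set
\[
Y=\{|f_{I_1}|>\alpha,\ |f_{I_2}|>\alpha,\ M'b\le c_0\alpha^2/K\}
\]
satisfies
\[
\alpha^5|Y|\lesssim K\sum_{\tau\in\cT}\|f_\tau\|_5^5+K^{1/2}\|(g-b)_+\|_{5/2}^{5/2}.
\]
Here $M'$ is the conjugate of $M$ by a linear map depending only on $I_1,I_2$.
\end{prop}

\begin{proof}
By (G1), possibly with $s<0$, we may assume that $I_1\subset[-1,0]$, $I_2\subset[1,\infty)$ and $\dist(I_1,I_2)=1$. Then $\delta\le\frac1{20}$. We take $M'=M$ in these coordinates.

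Put $G=g_\cT$ and $r=\alpha^2/K$. By Cauchy--Schwarz, $G>r$ on $Y$. Let $c_1\in(0,1)$ be a small constant. Among the dyadic squares $Q$ of side at most $\delta^{-2}$ with $\av G_Q>c_1r$, select the maximal ones. They are disjoint, and they cover $Y$ because $G$ is continuous.

Fix a selected square $Q$ of side $t$ that meets $Y$. The arcs $\gamma_\tau$ of the parabola over $[\min\tau-\delta,\max\tau+\delta]$ are disjoint, and the spectrum of $f_\tau$ is within $2/t$ of $\gamma_\tau$. Call $\tau$ long if $\gamma_\tau$ has length at least $1/t$, and short otherwise. If $t>\delta^{-2}/2$, every block is long. If $t\le\delta^{-2}/2$, the parent $\widehat Q$ of $Q$ has $\av G_{\widehat Q}\le c_1r$. In that case \eqref{lc} gives
\[
\sum_{\tau\text{ short}}\sup_Q|f_\tau|\le(CKc_1r)^{1/2}\le\alpha/2
\]
once $c_1$ is small. So on $Y\cap Q$, the sum over the long blocks of each $I_i$ has modulus at least $\alpha/2$.

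A convex curve has length $O(1/t)$ in a ball of radius $4/t$. Hence the $3/t$ neighborhoods of the long arcs have bounded overlap, and Lemma \ref{bil} yields
\[
|Y\cap Q|\lesssim\alpha^{-4}|Q|\av G_Q^2\lesssim\alpha^{-5}K^{1/2}|Q|\av G_Q^{5/2}.
\]
Since $Q$ meets $Y$, we have $\av b_Q\le Cc_0r\le\frac12\av G_Q$ once $c_0$ is small. Therefore $\av G_Q\le2\av{(G-b)_+}_Q$. Summing over $Q$ with \eqref{avg}, we get
\[
\alpha^5|Y|\lesssim K^{1/2}\|(G-b)_+\|_{5/2}^{5/2}.
\]
Now use $(G-b)_+\le|G-g|+(g-b)_+$ and \eqref{highq} with $q=5/2$.
\end{proof}

\subsection{Level sets at one height}

\begin{definition}
\emph{Masses} on $\Theta$ are numbers $m_\theta>0$ with sum at most $1$. For a block $\tau$ we write $m_\tau=\sum_{\theta\in\tau}m_\theta$. A $\delta$-sum has \emph{height} $\rho$ if $\|f_\theta\|_\infty^2\le\rho m_\theta$ for all $\theta$. Its \emph{energy} at that height is $\cE=\rho^2\|f\|_2^2$.
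\end{definition}

If $f$ has height $\rho$, then $g\le\rho$, and $f_\tau$ has height $\rho m_\tau$ for the masses $m_\theta/m_\tau$. We will often use the following grouping. If $K\ge1$ and every $m_\theta\le1/K$, then $\Theta$ can be partitioned into at most $3K$ blocks of mass at most $1/K$. Indeed, if we choose maximal such blocks from left to right, any two consecutive ones have total mass above $1/K$.

The first inequality below is Du's estimate \eqref{du}.

\begin{prop}\label{one}
If $f$ has height $\rho$, then for all $\lambda>0$,
\[
\lambda^6|\{|f|>\lambda\}|\lesssim\cE,\qquad\int_{|f|>\lambda}|f|^5\lesssim\frac\cE\lambda,\qquad\|f\|_5^5\lesssim\rho^{3/2}\|f\|_2^2 .
\]
\end{prop}

\begin{proof}
Let $W$ be the best constant in the first inequality over all $\delta$, all masses and all $\Theta$ with at most $n$ elements. It is finite because $|f|^2\le n\rho$. The second inequality holds with constant $6W$. Splitting the integral at $|f|=W^{1/4}\rho^{1/2}$ gives the third with constant $7W^{3/4}$. So it suffices to bound $W$ independently of $n$. By homogeneity we take $\lambda=2$.

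Let $A$ be a large constant and let $K=c_A/\rho$, with $c_A\le1$ small depending on $A$. If $K<A$, then $|\{|f|>2\}|\le\|f\|_2^2\lesssim_A\cE$. Assume that $K\ge A$. The $\theta$ with $m_\theta>1/K$ contribute at most $(\rho K)^{1/2}\le1$ to $|f|$. Group the others into at most $3A$ blocks $I$ of mass at most $1/A$, and apply Lemma \ref{bn} at level $1$. The first alternative holds on a set of measure $O(WA^{-2}\cE)$.

Split a transverse pair into at most $6K$ blocks $\tau$ of mass at most $1/K$. Apply Proposition \ref{broad} with $\alpha=1/(6A)$ and $b\equiv\rho$. The condition on $M'b$ holds everywhere if $c_A$ is small, and $(g-b)_+=0$. So the pair contributes
\[
\lesssim_AK\sum_\tau\|f_\tau\|_5^5\lesssim KW^{3/4}(\rho/K)^{3/2}\|f\|_2^2\lesssim_AW^{3/4}\cE .
\]
Thus $W\le CA^{-2}W+C_A(1+W^{3/4})$. Taking $A$ large gives $W\lesssim1$.
\end{proof}

\section{Proof of Theorem \ref{main} -- the case of many heights}

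\subsection{The density of a set selects a height}\label{sec:density}
In this subsection $\Theta\subset[0,1)$ carries masses $m_\theta$, and $\delta^{1/2}\le\ell\le1$. A \emph{cell} is a block of the form $\omega=\Theta\cap[j\ell,(j+1)\ell)$ with $j\in\Z$. We tile the plane by squares $B$ of side $\ell^{-2}$.

\begin{definition}
Let $0<\rho\le1$. A $\delta$-sum is \emph{$\rho$-spread} if it has height $\rho$ and $f_\omega=0$ for every cell with $m_\omega>\rho$. Let $0<\sigma\le1$. A set $E$ of finite measure has \emph{density} $\sigma$ if $\sigma/2<|E\cap B|/|B|\le\sigma$ for every $B$ that meets $E$.
\end{definition}

\begin{lemma}[Density lemma]\label{density}
Let $f$ be $\rho$-spread with energy $\cE$, and let $E$ have density $\sigma$. Put
\[
\eta=\eta(\rho,\sigma)=\min(\sigma/\rho^3,\rho^3/\sigma)^{1/1000}.
\]
Then $|\{x\in E:|f(x)|>\eta\}|\lesssim\eta\,(\cE+|E|)$.
\end{lemma}

\begin{proof}
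We may assume that $\eta$ is below a small absolute constant, since otherwise the claim is trivial. Delete the cells of mass above $\rho$, and sort the others by the residue of $j$ modulo $60$. It is enough to treat one residue class, at the level $2\beta$ with $\beta=\eta/120$. Set
\[
A=\eta^{-4},\qquad\alpha=\beta/(6A)\sim\eta^5,\qquad\Lambda=\eta^{-100}.
\]
In both cases below we apply Lemma \ref{bn} at level $\beta$, with at most $3A$ blocks $I$ of mass at most $1/A$. By Proposition \ref{one}, the first alternative holds on a set of measure $O(\beta^{-6}A^{-2}\cE)=O(\eta^2\cE)$. There are $O(\eta^{-8})$ transverse pairs, so it will suffice to show that each pair satisfies
\begin{equation}\label{pair}
|\{x\in E:|f_I|,|f_{I'}|>\alpha\}|\lesssim\alpha^{-5}\Lambda^{-1/2}(\cE+|E|)\sim\eta^{25}(\cE+|E|).
\end{equation}

\medskip
\noindent\textbf{Case 1: $\sigma=\Lambda^{-10}\rho^3$.}
Let $K=\Lambda/\rho\ge A$ and
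\[
b(x)=C\delta^2\int g(y)(1+\delta|x-y|)^{-10}dy .
\]
By \eqref{lc}, $b\ge g$ for a suitable $C$. Also $\|b\|_1\lesssim\|f\|_2^2$, and $b(x+z)\sim b(x)$ for $|z|\le2/\delta$. Each operator $M'$ commutes with translations, so $M'b$ has the last property too. The squares $B$ have side at most $1/\delta$, and $M'$ has the same weak $(1,1)$ norm as $M$. Hence for $v=b$ or $v=M'b$, and for $t\gtrsim\alpha^2/K$,
\begin{equation}\label{sparse}
|E\cap\{v>t\}|\le\sigma|\{v>t/C\}|\lesssim\sigma\alpha^{-2}K\|f\|_2^2=\alpha^{-2}\Lambda^{-9}\cE .
\end{equation}

The $\theta$ with $m_\theta>1/K$ contribute at most $(Kb)^{1/2}$ to $|f|$. By \eqref{sparse}, this is at most $\beta$ on $E$, apart from a set of measure $O(\eta\cE)$. Delete these $\theta$ and group the rest into the blocks $I$.

Split a transverse pair into at most $6K$ blocks $\tau$ of mass at most $1/K$, and apply Proposition \ref{broad} with the function $b$. The part of $E$ where the condition on $M'b$ fails is controlled by \eqref{sparse}. By Proposition \ref{one}, the rest of the set in \eqref{pair} has measure
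\[
\lesssim\alpha^{-5}K\sum_\tau\|f_\tau\|_5^5\lesssim\alpha^{-5}K(\rho/K)^{3/2}\|f\|_2^2=\alpha^{-5}\Lambda^{-1/2}\cE .
\]

\medskip
\noindent\textbf{Case 2: $\sigma=\Lambda^{10}\rho^3$.}
Since $\sigma\le1$, we have $\rho\le\Lambda^{-3}$. Let $K=1/(\Lambda\rho)\ge1$. The points $j\ell$ are $60\ell$-separated. So by (G4), $f=\sum_\omega f_\omega$ and $\phi_Bf=\sum_\omega\phi_Bf_\omega$ are $3\ell$-sums over these points. Every cell has mass at most $\rho\le\min(1/A,1/K)$. We may therefore form all blocks out of whole cells. Lemma \ref{bn} and Proposition \ref{broad} will be applied to these $3\ell$-sums.

Let $g'=\sum_\omega|f_\omega|^2$, and keep the notation $g=\sum_\theta|f_\theta|^2$. Group the cells into a family $\mathcal J$ of at most $3/\rho$ blocks of mass at most $\rho$. The bound \eqref{highq} applies to $g_{\mathcal J}-g$ when $f$ is viewed as a $\delta$-sum, and to $g_{\mathcal J}-g'$ when it is viewed as a $3\ell$-sum. With Proposition \ref{one}, this gives
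\begin{equation}\label{gg}
\|g'-g\|_{5/2}^{5/2}\lesssim\rho^{-1/2}\sum_{J\in\mathcal J}\|f_J\|_5^5\lesssim\rho^{-1/2}\rho^3\|f\|_2^2=\rho^{1/2}\cE .
\end{equation}

Split a transverse pair $I,I'$ into at most $6K$ blocks $\tau$ of mass at most $1/K$. For each $B$ that meets $E$, apply Proposition \ref{broad} to $\phi_B(f_I+f_{I'})$ with $b\equiv\|\phi\|_\infty^2\rho$. The condition on $M'b$ holds everywhere, because $\alpha^2/K\sim\eta^{-90}\rho$. Since $g\le\rho$,
\[
(|\phi_B|^2g'-b)_+\le|\phi_B|^2|g'-g| .
\]
Let $w$ be the sum of $|\phi_B|^5$ over these $B$. Then $w\lesssim1$ and $\int w\lesssim|E|/\sigma$. Summing over $B$ and using \eqref{gg}, we obtain
\[
\alpha^5|\{x\in E:|f_I|,|f_{I'}|>\alpha\}|\lesssim K\sum_\tau\int|f_\tau|^5w+\Lambda^{-1/2}\cE .
\]
Split each integral at $|f_\tau|=\Lambda/K$, and use Proposition \ref{one} for the large values:
\[
K\sum_\tau\int|f_\tau|^5w\lesssim K^2\Big(\frac\Lambda K\Big)^5\frac{|E|}\sigma+K\cdot\frac K\Lambda\Big(\frac\rho K\Big)^2\|f\|_2^2=\Lambda^{-2}|E|+\Lambda^{-1}\cE .
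\]
This proves \eqref{pair}.
\end{proof}

\begin{prop}\label{many}
Let $\rho$ range over the terms in $(0,1]$ of a geometric progression of ratio $4$. For each $\rho$, let $f^\rho$ be $\rho$-spread with energy $\cE_\rho$. Then
\[
\int\Phi\Big(\Big|\sum_\rho f^\rho\Big|\Big)\lesssim\sum_\rho\cE_\rho .
\]
\end{prop}

\begin{proof}
Fix $\lambda>0$. The series converges uniformly, so $E=\{|\sum_\rho f^\rho|>\lambda\}$ is bounded. Up to a null set, $E$ is a disjoint union of sets $E_\sigma$ of density $\sigma=1,\frac12,\frac14,\dots$.

Let $\eta_*=c\min(\lambda,\lambda^{-6})\le c$, where $c$ is a small absolute constant. Call $(\rho,\sigma)$ far if $\eta(\rho,\sigma)\le\eta_*$, and near otherwise. If either variable is fixed, the sum of $\eta(\rho,\sigma)$ over far pairs is $O(\eta_*)$, and the number of near pairs is at most some $L\sim1+|\log\lambda|$.

For small $c$ the far sum is at most $\lambda/2$. So at each point of $E_\sigma$, either $|f^\rho|>\eta(\rho,\sigma)$ for a far $\rho$, or $|f^\rho|>\lambda/(2L)$ for a near $\rho$. By Lemma \ref{density} and Proposition \ref{one},
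\[
|E_\sigma|\le C\eta_*|E_\sigma|+C\sum_{\rho\text{ far}}\eta(\rho,\sigma)\cE_\rho+CL^6\lambda^{-6}\sum_{\rho\text{ near}}\cE_\rho .
\]
For small $c$ the first term can be absorbed. Summing over $\sigma$ gives
\[
|E|\lesssim\lambda^{-6}(1+|\log\lambda|)^7\sum_\rho\cE_\rho .
\]
The right side is integrable against $\Phi'(\lambda)\,d\lambda$ on $(0,\infty)$.
\end{proof}

\subsection{Passing to shorter arcs}
Given masses and a partition $\cT$ into blocks, define for a $\delta$-sum $F$
\[
\cI_\cT(F)=\sum_{\tau\in\cT}m_\tau^4\int\Phi(|F_\tau|/m_\tau).
\]

\begin{prop}\label{jump}
There is an absolute constant $C_0\ge1$ with the following property. Let $\delta\le\frac1{20}$ and $\delta\le\ell\le4$. Let $F_1,F_2$ be $\delta$-sums over $\Theta_1\subset[-3,0]$ and $\Theta_2\subset[1,4]$, where each $\Theta_i$ carries its own masses. Let $\cT_i$ be the partition of $\Theta_i$ by a grid of intervals of length $\ell$. Assume that
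\begin{equation}\label{low}
\sum_{\theta\in\tau}|F_{i,\theta}|^2\le4m_\tau^2\qquad\text{for }\tau\in\cT_i,\ i=1,2 .
\end{equation}
Then
\[
|\{|F_1|>C_0,\ |F_2|>C_0\}|\lesssim\cI_{\cT_1}(F_1)^{1/2}\,\cI_{\cT_2}(F_2)^{1/2}.
\]
\end{prop}

\begin{proof}
Let $Y$ be the set on the left, and tile the plane by squares $Q$ of side $1/\ell$. We first study one of the two functions and omit the index $i$.

For $K=1,2,4,\dots$, let $\cT^K$ consist of the $\tau\in\cT$ with $\frac1{2K}<m_\tau\le\frac1K$. The numbers $\mu_K=\#\cT^K/K$ have sum at most $2$. Put
\[
G_K=\sum_{\tau\in\cT^K}|F_\tau|^2,\qquad d_K=G_K-\sum_{\tau\in\cT^K}\sum_{\theta\in\tau}|F_\theta|^2,
\]
\[
h_K=h_K(Q)=K\av{|d_K|}_Q,\qquad H(Q)=\sum_KK^{-2}\Psi(h_K).
\]
Split $K|d_K|$ into its values above and below $1$. Then \eqref{avg} and \eqref{split} give $\sum_Q|Q|\Psi(h_K)\lesssim\int\Psi(K|d_K|)$. By \eqref{highpsi} applied to $K\sum_{\tau\in\cT^K}F_\tau$, this is $\lesssim K^{-2}\sum_{\tau\in\cT^K}\int\Phi(K|F_\tau|)$. Hence
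\begin{equation}\label{Hsum}
\sum_Q|Q|H(Q)\lesssim\cI_\cT(F).
\end{equation}

From \eqref{low} we get $\av{G_K}_Q\lesssim(\mu_K+h_K)/K$. By Cauchy--Schwarz and \eqref{lc},
\begin{equation}\label{supK}
\sum_{\tau\in\cT^K}\sup_Q|F_\tau|\lesssim\big(K\mu_K\av{G_K}_Q\big)^{1/2}\lesssim\mu_K+h_K .
\end{equation}
Suppose that $Q$ meets $Y$ and that $C_0$ is large. Then \eqref{supK} forces $\sum_Kh_K>1$. Let $K_*$ be the first index with $\sum_{K\le K_*}h_K>1$. By \eqref{supK} again, the classes $K<K_*$ contribute at most $C_0/2$ to $|F|$ on $Q$. We claim that the other classes satisfy
\begin{equation}\label{light}
\sum_{K\ge K_*}\av{G_K}_Q\lesssim H(Q)^{1/2}.
\end{equation}

Since $\sum_{K\le K_*}(K/K_*)^{1/2}<4$, some $K\le K_*$ has $h_K\ge\frac14(K/K_*)^{1/2}$. This one term shows that $H(Q)\gtrsim K_*^{-2}$. For $K\ge K_*$, put $t_K=(K/K_*)^{1/2}\ge1$. Considering the cases $h_K\le t_K$ and $h_K>t_K$, we see that $h_K\le t_K+t_K^{-1/4}\Psi(h_K)^{1/2}$. By Cauchy--Schwarz,
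\[
\sum_{K\ge K_*}\frac{\mu_K+h_K}K\lesssim\frac1{K_*}+\Big(\sum_{K\ge K_*}t_K^{-1/2}\Big)^{1/2}H(Q)^{1/2}\lesssim H(Q)^{1/2},
\]
which proves \eqref{light}.

Now restore the index $i$. Apply Lemma \ref{bil} to the classes $K\ge K_*$ of each $F_i$, where $K_*$ depends on $i$ and $Q$. The overlap condition holds because the blocks come from a grid of spacing $\ell\ge\delta$. We get $|Y\cap Q|\lesssim|Q|H_1(Q)^{1/2}H_2(Q)^{1/2}$. Sum over $Q$, using Cauchy--Schwarz and \eqref{Hsum}.
\end{proof}

\section{Deducing Theorem \ref{main} from Propositions \ref{many} and \ref{jump}}

Call a $\delta$-sum \emph{thin} if each $f_\theta$ has spectrum in $P_\theta(\delta/2)$. For real $n\ge2$, let $\cD(n)$ be the best constant in
\[
\|f\|_6\le\cD(n)\Big(\sum_\theta\|f_\theta\|_6^2\Big)^{1/2}
\]
over all $\delta>0$ and all thin $\delta$-sums with $\diam\Theta\le n\delta$. Such a set has at most $n$ elements, so $1\le\cD(n)\le n^{1/2}$.

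\begin{theorem}\label{rec}
For all $n\ge2$ and all integers $N\ge1$,
\[
\cD(n)^6\lesssim N^{14}\log n+N^6\,\cD\big(4n^{2^{-N}}\big)^6 .
\]
\end{theorem}

\subsection{Reduction to a bilinear estimate}
Consider pairs $f_1,f_2$ of thin $\delta$-sums over $\Theta_1\subset[-3,0]$ and $\Theta_2\subset[1,4]$ with
\begin{equation}\label{adm}
\tfrac1n\le\delta\le\tfrac1{20},\qquad\diam\Theta_i\le n\delta,\qquad\sum_{\theta\in\Theta_i}\|f_{i,\theta}\|_6^2=1 .
\end{equation}
Let $\cB(n)$ be the supremum of $\int\min(|f_1|,|f_2|)^6$ over these pairs, or $0$ if there are none.

\begin{lemma}\label{reduce}
$\cD(n)^6\lesssim1+\cB(n)$.
\end{lemma}

\begin{proof}
Write $\cD=\cD(n)$ and $\cB=\cB(n)$. Let $f$ be as in the definition of $\cD$. Omit any terms that vanish, and normalize so that the masses $m_\theta=\|f_\theta\|_6^2$ have sum $1$. Let $K\ge1$ and $\epsilon>0$. The $\theta$ with $m_\theta>1/K$ contribute at most $K^{1/2}$ to $\|f\|_6$. Delete them, and group the others into a family $\cT$ of at most $3K$ blocks of mass at most $1/K$. Then $\|g\|_3\le1$, and \eqref{highq} with $q=3$ gives $\|g_\cT-g\|_3\lesssim K^{-1/3}\cD^2$.

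It remains to bound the $O(K^2)$ cross terms $f_I\overline{f_{I'}}$ in $|f|^2$, where $I<I'$ belong to $\cT$. Choose $a$ strictly between $I$ and $I'$. For $s\in\Z$, let $U_s\subset I$ and $V_s\subset I'$ consist of the $\theta$ with $2^s\le|\theta-a|<2^{s+1}$. With the evident notation for unions,
\begin{equation}\label{whitney}
f_I\overline{f_{I'}}=\sum_sf_{U_s}\overline{f_{V_{\le s}}}+\sum_sf_{U_{<s}}\overline{f_{V_s}} .
\end{equation}
A nonzero term with index $s$ has spectrum in $\{|\xi_1|\sim2^s\}$. It involves two blocks $U<V$ with $\dist(U,V)\ge2^s$ and $\diam(U\cup V)\le2^{s+2}$. Rescale so that $\max U=0$ and $\min V=1$, and normalize $f_U$ and $f_V$. This produces a pair as in \eqref{adm}. For $u,v\ge0$ we have $(uv)^3\le\epsilon^3(u^6+v^6)+\epsilon^{-3}\min(u,v)^6$. Hence
\[
\|f_Uf_V\|_3\lesssim X(m_Um_V)^{1/2},\qquad X=\epsilon\cD^2+\epsilon^{-1}\cB^{1/3}.
\]
Apply the Littlewood--Paley inequality in $x_1$ and Minkowski's inequality to each sum in \eqref{whitney}. This gives
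\[
\|f_I\overline{f_{I'}}\|_3\lesssim X\Big(\sum_s(m_{U_s}+m_{V_s})\Big)^{1/2}\le X .
\]
Altogether $\cD^2\lesssim K+K^{-1/3}\cD^2+K^2X$. Choose $K$ large and then $\epsilon$ small.
\end{proof}

\subsection{Heights and pruning}
Fix a pair as in \eqref{adm}. The following construction is made for each of $f_1,f_2$, and we omit the index. Use the masses
\[
m_\theta=\tfrac12\|f_\theta\|_6^2+\tfrac1{2\#\Theta}.
\]
They have sum $1$, and each is at least $1/(2n)$.

Choose $\psi_\theta$ with spectrum in $P_\theta(\delta)$, with $\widehat\psi_\theta=1$ on $P_\theta(\delta/2)$, and with $\|\psi_\theta\|_1\le C_1$ for an absolute constant $C_1$. For $\rho\in4^\Z$, put
\[
f_\theta^\rho=\psi_\theta*\big(f_\theta1_{\{\rho m_\theta/4<C_1^2|f_\theta|^2\le\rho m_\theta\}}\big),\qquad e(\theta,\rho)=\rho^2\|f_\theta^\rho\|_2^2 .
\]
Then $f_\theta=\sum_\rho f_\theta^\rho$, uniformly and in $L^2$. The $\delta$-sum $f^\rho=\sum_\theta f^\rho_\theta$ has height $\rho$, and
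\begin{equation}\label{budget}
\sum_{\theta,\rho}e(\theta,\rho)\lesssim\sum_\theta m_\theta^{-2}\|f_\theta\|_6^6\lesssim1 .
\end{equation}

Let $\ell_0=4$, and let $\ell_{k+1}$ be the least element of $2^\Z$ that is at least $(\delta\ell_k)^{1/2}$. By induction,
\begin{equation}\label{scales}
\delta\le\ell_{k+1}\le\ell_k\le4n^{2^{-k}}\delta .
\end{equation}
Let $\cT_k$ be the partition of $\Theta$ by the intervals $\min\Theta+[j\ell_k,(j+1)\ell_k)$. These partitions are nested, and $\cT_0=\{\Theta\}$. Write $\cI_k=\cI_{\cT_k}$, and let $m_k(\theta)$ be the mass of the block of $\cT_k$ that contains $\theta$. For $\alpha\in2^\Z$, define the pruned functions
\[
F^{\alpha,k}=\frac1\alpha\sum_\theta\ \sum_{\rho\le\alpha^2m_k(\theta)}f_\theta^\rho .
\]
The $\theta$ components of $F^{\alpha,k}$ and of $F^{\alpha,k}-F^{\alpha,k+1}$ are bounded by $2(m_k(\theta)m_\theta)^{1/2}$. So both functions satisfy \eqref{low} for the partition $\cT_k$.

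\begin{lemma}[Properties of $F^{\alpha,k}$]\label{prune}
Uniformly in $k\ge0$,
\begin{align}
\sum_\alpha\alpha^6\,\cI_k(F^{\alpha,k}-F^{\alpha,k+1})&\lesssim\log n,\label{p1}\\
\sum_\alpha\alpha^6\sum_{\tau\in\cT_k}m_\tau^{-1}\|\alpha^{-1}f_\tau-F_\tau^{\alpha,k}\|_5^5&\lesssim1,\label{p2}\\
\sum_\alpha\alpha^6\,\cI_k(F^{\alpha,k})&\lesssim\min\big(\cD(n),\cD(4n^{2^{-k}})\big)^6.\label{p3}
\end{align}
\end{lemma}

\begin{proof}
Fix $\alpha$ and $\tau\in\cT_k$, and give $\tau$ the masses $m_\theta/m_\tau$. The function $u^\rho=f_\tau^\rho/(\alpha m_\tau)$ has height $\rho'$ and energy $\cE'_\rho$, where
\begin{equation}\label{norm}
\rho'=\frac\rho{\alpha^2m_\tau},\qquad\alpha^6m_\tau^4\,\cE'_\rho=\sum_{\theta\in\tau}e(\theta,\rho).
\end{equation}

The function $(F_\tau^{\alpha,k}-F_\tau^{\alpha,k+1})/m_\tau$ is the sum of the $u^\rho_\theta$ over the pairs $(\theta,\rho)$ with $\theta\in\tau$ and
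\begin{equation}\label{range}
m_{k+1}(\theta)<\rho/\alpha^2\le m_k(\theta).
\end{equation}
Rescale the grid interval of $\tau$ to $[0,1)$. We are then in the setting of \S\ref{sec:density}, with $\delta/\ell_k$ in place of $\delta$ and with $\ell=\ell_{k+1}/\ell_k\ge(\delta/\ell_k)^{1/2}$. The cells are the blocks of $\cT_{k+1}$ inside $\tau$. Condition \eqref{range} says that $\rho'\le1$ and that the cell of $\theta$ has normalized mass below $\rho'$. So the retained part of $u^\rho$ is $\rho'$-spread. By Proposition \ref{many} and \eqref{norm},
\[
\alpha^6\,\cI_k(F^{\alpha,k}-F^{\alpha,k+1})\lesssim\sum_{(\theta,\rho)\text{ satisfying \eqref{range}}}e(\theta,\rho).
\]
All masses lie in $[1/(2n),1]$, so each pair satisfies \eqref{range} for $O(\log n)$ values of $\alpha$. Now \eqref{budget} gives \eqref{p1}.

Next, $(\alpha^{-1}f_\tau-F_\tau^{\alpha,k})/m_\tau=\sum_{\rho'>1}u^\rho$. Proposition \ref{one} gives $\|u^\rho\|_5^5\lesssim(\rho')^{-1/2}\cE'_\rho$. By the triangle inequality and H\"older's inequality,
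\[
\Big\|\sum_{\rho'>1}u^\rho\Big\|_5^5\lesssim\sum_{\rho'>1}(\rho')^{-1/4}\cE'_\rho .
\]
Multiply by $\alpha^6m_\tau^4$ and use \eqref{norm}. For fixed $\tau$ and $\rho$, the sum of $(\rho')^{-1/4}$ over the $\alpha$ with $\rho'>1$ is $O(1)$. So \eqref{budget} gives \eqref{p2}.

Finally, $\sum_\alpha\alpha^6\Phi(t/\alpha)\lesssim t^6$ for $t\ge0$. Together with \eqref{split} and \eqref{p2}, this shows that
\[
\sum_\alpha\alpha^6\,\cI_k(F^{\alpha,k})\lesssim1+\sum_{\tau\in\cT_k}m_\tau^{-2}\|f_\tau\|_6^6 .
\]
Each $f_\tau$ is thin and has $\sum_{\theta\in\tau}\|f_\theta\|_6^2\le2m_\tau$. By \eqref{adm} and \eqref{scales}, $\diam\tau\le\min(n,4n^{2^{-k}})\delta$. The definition of $\cD$ now gives \eqref{p3}.
\end{proof}

\subsection{Proofs of Theorems \ref{rec} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{rec}]
For a pair as in \eqref{adm} and $\alpha\in2^\Z$, let
\[
Y_\alpha=\{\min(|f_1|,|f_2|)>(N+2)C_0\alpha\}.
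\]
Then $\int\min(|f_1|,|f_2|)^6\lesssim N^6\sum_\alpha\alpha^6|Y_\alpha|$. At each point of $Y_\alpha$, one of the following holds.
\begin{enumerate}
\item[(i)] $|\alpha^{-1}f_i-F_i^{\alpha,0}|>C_0$ for some $i$.
\item[(ii)] $|F_i^{\alpha,k}-F_i^{\alpha,k+1}|>C_0$ and $|F_{3-i}^{\alpha,k}|>C_0$ for some $i$ and some $k<N$.
\item[(iii)] $|F_1^{\alpha,N}|>C_0$ and $|F_2^{\alpha,N}|>C_0$.
\end{enumerate}
Indeed, if (i) fails, then the inequality $\min_i|F_i^{\alpha,k}|>(N+1-k)C_0$ holds for $k=0$. Take the largest $k\le N$ for which it holds. If $k=N$ we have (iii), and otherwise we have (ii).

We bound the contribution of each case to $\sum_\alpha\alpha^6|Y_\alpha|$. Case (i) contributes $O(1)$, by Chebyshev's inequality and \eqref{p2} with $k=0$. In case (ii), fix $i$ and $k$ and apply Proposition \ref{jump} with $\ell=\ell_k$. By Cauchy--Schwarz in $\alpha$, \eqref{p1} and \eqref{p3}, the contribution is
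\begin{align*}
&\lesssim\Big(\sum_\alpha\alpha^6\cI_k(F_i^{\alpha,k}-F_i^{\alpha,k+1})\Big)^{1/2}\Big(\sum_\alpha\alpha^6\cI_k(F_{3-i}^{\alpha,k})\Big)^{1/2}\\
&\lesssim(\log n)^{1/2}\cD(n)^3 .
\end{align*}
In the same way, Proposition \ref{jump} and \eqref{p3} show that case (iii) contributes $O(\cD(4n^{2^{-N}})^6)$. Taking the supremum over pairs and using Lemma \ref{reduce},
\[
\cD(n)^6\le CN^7(\log n)^{1/2}\cD(n)^3+CN^6\cD\big(4n^{2^{-N}}\big)^6 .
\]
The first term is at most $\frac12\cD(n)^6+\frac12C^2N^{14}\log n$. Since $\cD(n)$ is finite, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C$ be the constant in Theorem \ref{rec}, and fix $N\ge2$ with $CN^62^{1-N}\le\frac12$. For $T\ge2$, the quantity $Z=\sup_{2\le n\le T}\cD(n)^6/\log n$ is finite. If $4^{2^N}\le n\le T$, then $4n^{2^{-N}}\le n^{2^{1-N}}$, so Theorem \ref{rec} gives
\[
\cD(n)^6\le\big(CN^{14}+\tfrac12Z\big)\log n .
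\]
For $n<4^{2^N}$ we have $\cD(n)\le n^{1/2}\lesssim1$. Hence $Z\le C'+\frac12Z$ with $C'$ independent of $T$. This proves that $\cD(n)\lesssim(\log n)^{1/6}$ for all $n\ge2$.

Let $\delta=C_2R^{-1/2}$ with $C_2$ a large constant. Each box in the definition of $D_6(R)$ lies in a cap $P_\theta(\delta/2)$ with $|\theta|\le1$, and any interval of length $20\delta$ contains the labels $\theta$ of $O(1)$ boxes. So $f$ splits into $O(1)$ thin $\delta$-sums, and
\[
D_6(R)\lesssim\cD(2R^{1/2})\lesssim(\log R)^{1/6}.
\]
The matching lower bound is Bourgain's \cite{Bo}.
\end{proof}

\section*{Appendix}

Let $\mathcal K$ be the class of $C^2$ functions $h$ on $\R$ with $h(0)=h'(0)=0$ and $\frac12\le h''\le2$. We check that the upper bound in Theorem \ref{main} holds for the graph of $h$ over $[-1,1]$, uniformly for $h\in\mathcal K$. After a finite subdivision and affine maps, this covers every compact $C^2$ curve of positive curvature, including the circle.

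Define the caps by
\[
P_\theta(\delta)=\{|\xi_1-\theta|\le\delta,\ |\xi_2-h(\theta)-h'(\theta)(\xi_1-\theta)|\le\delta^2\}.
\]
In (G1), use the map
\[
\xi\mapsto\big(s^{-1}(\xi_1-a),\,s^{-2}(\xi_2-h(a)-h'(a)(\xi_1-a))\big).
\]
It sends the caps of $h$ to the caps of $u\mapsto s^{-2}(h(a+su)-h(a)-h'(a)su)$, and this function belongs to $\mathcal K$. Accordingly, $W$, $\cD$ and $\cB$ are defined with an additional supremum over $\mathcal K$.

For (G2), Taylor's theorem gives $|\xi_2-h(\xi_1)|\le2\delta^2$ on each cap. Let $\xi\in P_\theta(\delta)$ and $\xi'\in P_{\theta'}(\delta)$ with $\theta'\ge\theta+20\delta$. The slope of $\xi'-\xi$ is within $\delta/4$ of the mean of $h'$ over $[\xi_1,\xi_1']$. This mean is at least $h'(\xi_1)+\frac{18}4\delta\ge h'(\theta)+\frac52\delta$, and likewise it is at most $h'(\theta')-\frac52\delta$. So the slope lies strictly between $h'(\theta)$ and $h'(\theta')$, and in Lemma \ref{high} we take $a_\tau=h'(\min\tau)$ and $b_\tau=h'(\max\tau)$.

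Fact (G3) holds with the same numbers, since $h'(u)$ lies between $u/2$ and $2u$. For (G4), a point of $P_\theta(\delta)+B(0,\ell^2)$ has abscissa within $3\ell$ of $a$. Its vertical distance from the tangent line at $a$ is at most $2\delta^2+4\ell^2+3\ell^2\le9\ell^2$.

Apart from (G1)--(G4), the proof used only that the curve is convex and has bounded slope over $[-4,5]$. It therefore applies to $\mathcal K$ with no other change.

\end{document}
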